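\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\scrL}{\mathscr{L}}
\newcommand{\oH}{\overline{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hk}{\mathsf{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

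\title{Stationary correctors and optimal rates for non-local Hamilton-Jacobi-Bellman equations in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider convex Hamilton-Jacobi-Bellman equations with a vanishing $\alpha$-stable operator, $1<\alpha<4/3$, in a medium generated by independent random variables. The disorder need not be small. Outside its flat spot and an exceptional set of dimension less than $n$, the effective Hamiltonian is $C^{1,s}$ for every $s<1$ and the cell problem has an exact solution. For $n\ge3$ this corrector is stationary and unique, and plane waves homogenize at the rate $\eps$ of periodic media, up to logarithms. For $n=2$ the exponent of convergence is $(\alpha+1)/(2\alpha)$. These exponents are sharp and agree with those of the linear equation, so at these slopes there is no strong disorder regime. We also find the sharp rate $\eps^{1-1/\alpha}$ for Lipschitz data. The proof rests on a large-scale regularity theory, which shows that the optimally controlled process spreads like the noise that drives it.

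\bigskip
\noindent{\bf Mathematics subject classification (MSC 2020)}: 35B27, 35F21, 47G20, 60K37.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the non-local Hamilton-Jacobi-Bellman (HJB) equation
\begin{equation}\label{HJB}
\left\{\begin{aligned}
&\partial_t u_\eps=\eps^{\alpha-1}\scrL u_\eps+H\left(\nabla u_\eps,\frac x\eps,\omega\right), && (t,x)\in(0,\infty)\times\R^n,\\
&u_\eps(0,x)=u_0(x), && x\in\R^n,
\end{aligned}\right.
\end{equation}
with $n\ge2$, $1<\alpha<2$, a random convex Hamiltonian $H$, and
\[
\scrL u(x)=\int_{\R^n}\big[u(x+y)-u(x)-y\cdot\nabla u(x)\big]\,\nu(\mathrm dy),\qquad \nu(\mathrm dy)=\frac{K(y/|y|)}{|y|^{n+\alpha}}\dd y .
\]
The function $K$ is smooth, even and positive on the unit sphere. Jing and Zhang \cite{JZ} proved that in stationary ergodic media $u_\eps$ converges almost surely to the solution of
\begin{equation}\label{hHJ}
\partial_t\overline u=\oH(\nabla\overline u),\qquad \overline u(0,\cdot)=u_0,
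\end{equation}
for a deterministic convex function $\oH$, and they asked for the rate of convergence. We determine it for $\alpha<4/3$. The answer shows that in this range \eqref{HJB} behaves much better than its local counterparts are expected to.

For first order and viscous equations, qualitative homogenization goes back to \cite{Sou,RT,LS05,KRV}. Algebraic rates, with exponents that are not expected to be sharp, were found by Armstrong, Cardaliaguet and Souganidis \cite{ACS} and by Armstrong and Cardaliaguet \cite{AC}. See \cite{Guo} for dynamic media and \cite{CRT} for periodic non-local equations. The true fluctuations in the local case are conjectured to be of Kardar-Parisi-Zhang (KPZ) type, except for weak disorder in high dimensions \cite{BK}. In the plane this would mean an error of order $\eps^{2/3}$.

Two further questions are tied to the rate. The first is whether the cell problem has solutions, called correctors. It may have none \cite{LS03}. Cardaliaguet and Souganidis \cite{CS} constructed correctors with stationary gradients at extreme points of the sublevel sets of $\oH$. Correctors that are themselves stationary are known mainly for weak disorder and a quadratic Hamiltonian, through the Hopf-Cole transform \cite{Kif,DGRZ}. The second question is whether $\oH$ is differentiable. This corresponds to strict convexity of the limit shape in first-passage percolation, which was established only recently for the planar exponential model \cite{OAI}. The dual property, differentiability of the effective Lagrangian, is known for a class of dynamic media \cite{BD}. For \eqref{HJB} we treat the rate and both of these questions together, for a general convex Hamiltonian and disorder of any strength.

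\subsection*{Notations and assumptions}
Let $\omega=(\omega_z)_{z\in\Z^n}$ be independent and identically distributed, with law $\bP$, expectation $\bE$ and shifts $\sigma_z$. The following hypotheses are called Assumption ({\bf A}).
\begin{itemize}
\item[({\bf A1})] $H$ is convex in $p$, and $c_1|p|^\beta-c_2\le H(p,x,\omega)\le c_3|p|^\beta+c_4$ for some $\beta>1$ and $c_i>0$.
\item[({\bf A2})] $H$ is smooth in $(p,x)$. Each derivative is bounded for bounded $p$, uniformly in $(x,\omega)$, and $|D_xH|\le c_5(1+|p|^\beta)$.
\item[({\bf A3})] $H(p,x+z,\omega)=H(p,x,\sigma_z\omega)$ for $z\in\Z^n$. For some $\ell_0>0$, the function $H(\cdot,x,\omega)$ depends only on those $\omega_z$ for which $x\in B(z):=B_{\ell_0}(z)$.
\end{itemize}
An example is $\frac12|p|^2+V(x,\omega)$, with $V$ a smooth bounded local function of a Poisson process. A random field is \emph{stationary} if it obeys the shift relation in ({\bf A3}). We usually omit $\omega$.

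A function is \emph{regular} if it is smooth and all its derivatives of order at least one are bounded. We put $\langle x\rangle=(1+|x|^2)^{1/2}$. The data $u_0$ are Lipschitz. Of $u_\eps$ we use only that it is a viscosity solution and that $u_\eps-u_0$ is bounded on bounded time intervals. Constants $C,c>0$ depend on the data and on parameters that have been fixed, but never on $\omega$ or on the scales $\eps,T,\tau$.

We write $Y=\cO(a)$ if $\|Y\|_{L^m(\bP)}\le Cm^Ca$ for all $m\ge2$. Equivalently, $Y/a$ has a stretched exponential tail. Powers of $\cO(1)$ variables are $\cO(1)$. Taking $m$ of order $\log T$ shows that the maximum of $T^C$ variables, each $\cO(a)$ with the same constants, is $\cO(a\log^CT)$.

For $T\ge1$, let $v_p^T$ be the bounded solution of the approximate cell problem
\begin{equation}\label{cellT}
T^{-1}v_p^T=\scrL v_p^T+H(p+\nabla v_p^T,x)\quad\text{in }\R^n,
\end{equation}
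and set
\[
\oH_T(p)=T^{-1}\bE\, v_p^T(0),\qquad \oH=\limsup_{T\to\infty}\oH_T,\qquad \cB=\{p:\oH(p)>\min\oH\}.
\]
The function $\oH$ is convex and superlinear. The compact set $\R^n\setminus\cB$ is its \emph{flat spot}. We show that on $\cB$ the upper limit is a limit and gives the effective Hamiltonian of \eqref{HJB}, so the qualitative theorem of \cite{JZ} is not needed. Finally, $w_\eps(x)=\eps v_p^{1/\eps}(x/\eps)$ solves the time-independent version of \eqref{HJB},
\[
w_\eps=\eps^{\alpha-1}\scrL w_\eps+H(p+\nabla w_\eps,x/\eps).
\]

\subsection{Main results}

\begin{thm}\label{thm:main}
Assume {\upshape({\bf A})} and $1<\alpha<4/3$. There is an open set $\cR\subset\cB$ such that $\cB\setminus\cR$ has Hausdorff dimension less than $n$ and $\oH\in C^{1,s}_{\rm loc}(\cR)$ for every $s<1$. For each $p\in\cR$ the following hold.
\begin{itemize}
\item[(i)] Almost surely, $v_p^T-v_p^T(0)$ converges locally uniformly, as $T\to\infty$, to a regular solution of the cell problem
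\begin{equation}\label{cell}
\scrL\chi_p+H(p+\nabla\chi_p,x)=\oH(p)\quad\text{in }\R^n .
\end{equation}
Its gradient is stationary, and $|\chi_p(x)|\le|x|^{3/4}$ for large $|x|$.
\item[(ii)] Let $n\ge3$. After addition of a random constant, $\chi_p$ is stationary and $\chi_p(0)=\cO(1)$. Up to constants, it is almost surely the only regular solution of \eqref{cell} that grows more slowly than every positive power of $|x|$.
\item[(iii)] Let $u_0(x)=p\cdot x$ and $\delta>0$. There is $\cY=\cO(1)$ such that, for all $\eps\le1/2$,
\[
\sup_{t\le1,\,|x|\le1}\Big(|u_\eps-\overline u|+|w_\eps-\oH(p)|\Big)\le
\begin{cases}\cY\,\eps|\log\eps|^C,& n\ge3,\\[2pt] \cY\,\eps^{\frac{\alpha+1}{2\alpha}-\delta},& n=2.\end{cases}
\]
\end{itemize}
\end{thm}

The exponents in (iii) cannot be improved.

\begin{thm}\label{thm:sharp}
In the setting of Theorem \ref{thm:main}, let $H=H_0(p)+\sum_z\omega_z\varphi(x-z)$, where $0\le\varphi\in C_c^\infty(\R^n)$ and $\sum_z\varphi(\cdot-z)>0$. Suppose that $\omega_0$ has a density $\mathsf f\in C_c^1(\R)$ with $\int(\mathsf f')^2/\mathsf f<\infty$. Then, for $p\in\cR$ and small $\eps$, the standard deviation of $w_\eps(0)$ is at least $c\eps$ if $n\ge3$, and at least $c\eps^{(\alpha+1)/(2\alpha)}$ if $n=2$.
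\end{thm}

For general data the smoothing of corners by $\eps^{\alpha-1}\scrL$ produces a larger error than the medium does. No exceptional set appears in this case.

\begin{thm}\label{thm:lip}
Assume {\upshape({\bf A})} and $1<\alpha<4/3$, and let $\cK\subset\cB$ be compact and convex. There are $C$ and $\cY=\cO(1)$ such that, whenever $\nabla u_0\in\cK$ almost everywhere and $\eps\le1/\cY$,
\[
\sup_{t\le1,\,|x|\le1}|u_\eps-\overline u|\le C\eps^{1-1/\alpha}.
\]
\end{thm}

This rate is attained when $H=H(p)$ is affine on $\cK$ and $u_0$ has a corner, because \eqref{HJB} is then linear.

The mechanism behind Theorem \ref{thm:main} is the following. A first concentration argument bounds the fluctuations of the optimal gain over time $t$ by $t^{1/2}$. At a slope where $\oH$ has bounded curvature, steering a distance $d$ away from the mean trajectory costs at least about $d^2/t$. The control therefore causes a deviation of at most $t^{3/4}$. The noise causes a deviation $t^{1/\alpha}$, which is larger exactly when $\alpha<4/3$. So the controller cannot afford to hold the process in favourable parts of the medium. The process spreads, each site has little influence, and a second concentration argument gives the optimal bound.

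Several ingredients come from elsewhere. The exponent $3/4$ in directions of curvature is that of Newman and Piza \cite{NP} in first-passage percolation. The passage from a suboptimal rate to large-scale regularity, and then through the Green function to an optimal rate, follows the theory of linear elliptic homogenization \cite{AvL,GO,ArL}. We use a dyadic martingale decomposition as in Peligrad and Utev \cite{PU}. Reducing oscillation by means of a single jump is in the spirit of Silvestre \cite{Sil}. In the physics literature, Katzav \cite{Kat} predicted regimes of the fractional KPZ equation that have the exponents of the linear equation.

We close with the limits of the results. For $\alpha\ge4/3$ we obtain only the rate $\eps^{1/2-\delta}$ for plane waves with $p\in\cB$, which follows from Proposition \ref{prop:base} and Lemma \ref{lem:comp}. We do not know whether $4/3$ is the true threshold, or whether $\cR=\cB$. The flat spot is not treated; for first order equations convergence there can be arbitrarily slow \cite{ACS}.

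\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects facts about the jump process and \eqref{cellT}. Section \ref{sec:base} proves the bound $T^{1/2}$. Section \ref{sec:reg}, the core of the paper, develops the large-scale regularity theory. Section \ref{sec:Hbar} applies it to $\oH$, and Section \ref{sec:proofs} proves Theorems \ref{thm:main} and \ref{thm:sharp}. Theorem \ref{thm:lip} is proved in Section \ref{sec:lip}.

\section{Preliminaries on the non-local equation}\label{sec:prelim}

\subsection{The jump process}
Let $L_t$ be the symmetric $\alpha$-stable process with generator $\scrL$. By scaling and Doob's inequality, $\sup_{s\le t}|L_s|$ has $L^a$ norm at most $C_at^{1/\alpha}$ for $1\le a<\alpha$. The density of $L_t$ satisfies (see \cite{CK})
\begin{equation}\label{heat}
\hk_t(x)\asymp \frac{t}{(t^{1/\alpha}+|x|)^{n+\alpha}},\qquad\text{hence}\qquad \hk_t(x+y)\le C\big(1+t^{-1/\alpha}|y|\big)^{n+\alpha}\hk_t(x).
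\end{equation}

For a bounded regular vector field $b$, let $\PP_x$ and $\EE_x$ refer to the solution of
\[
\mathrm dX_t=b(X_t)\dd t+\mathrm dL_t,\qquad X_0=x.
\]
Its generator is $\cA_b=\scrL+b\cdot\nabla$, and Dynkin's formula applies to regular functions. Put $\varrho_t=\sup_{s\le t}|X_s-x|$. If $\tau\ge1$ and a random time $\theta$ satisfies $\PP_x(\theta>t)\le3e^{-t/\tau^2}$, then
\begin{equation}\label{tail}
\EE_x\big[(1+\theta)\varrho_\theta\one_{\{\varrho_\theta>R\}}\big]\le C\tau^6R^{-(\alpha-1)/2},
\end{equation}
where $C$ depends on $b$ only through $\|b\|_\infty$. Indeed, with $a=(1+\alpha)/2$ we have $\varrho\one_{\{\varrho>R\}}\le R^{1-a}\varrho^a$. Split according to the integer part of $\theta/\tau^2$, and use H\"older's inequality with $\|\varrho_t\|_{a'}\le Ct$ for $t\ge1$ and some $a'\in(a,\alpha)$.

The \emph{drift} of a regular function $v$, at slope $p$, is $b=D_pH(p+\nabla v,x)$. Convexity of $H$ gives the following inequality. If $\scrL v+H(p+\nabla v,x)=F$ and $\scrL v'+H(p+h+\nabla v',x)=F'$, and $b$ is the drift of $v$, then
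\begin{equation}\label{convex}
\cA_b(v-v')\ge F-F'+h\cdot b .
\end{equation}

\subsection{The approximate cell problem}
We also need a penalized version of \eqref{cellT}. Fix a smooth convex function $\psi$ with $\psi=0$ on $(-\infty,0]$ and $\psi'=1$ on $[1,\infty)$. Consider
\begin{equation}\label{pen}
g(v)=\scrL v+H(q+\nabla v,x),\qquad\text{where } g(s)=\frac sT\ \text{ or }\ g(s)=\frac sT-\psi(\mu T-s).
\end{equation}

\begin{lem}\label{lem:reg}
Let $q$ and $\mu$ lie in bounded sets. Equation \eqref{pen} has a unique bounded regular solution. It satisfies $|v|\le CT$, $|g(v)|\le C$ and $|D^kv|\le C_k$ for $k\ge1$. The same gradient bound holds for every regular solution of \eqref{cell}. The function $v_q^T$ is smooth in $(q,T)$ and convex in $q$, and
\[
|\partial_Tv_q^T|\le C,\qquad |D_x^k\nabla_qv_q^T|\le C_kT\ \ (k\ge0),\qquad |D_q^2v_q^T|\le CT^3.
\]
\end{lem}

\begin{proof}
The maximum principle gives uniqueness and $\inf H(q,\cdot)\le g(v)\le\sup H(q,\cdot)$, hence $|v|\le CT$.

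For the gradient we use Bernstein's method, which needs only $g'\ge0$ and $|g(v)|\le C$. Let $S=\sup|\nabla v|$ and $J(x)=\int|\nabla v(x+y)-\nabla v(x)|^2\nu(\mathrm dy)$. With $b$ the drift of $v$,
\[
\cA_b|\nabla v|^2=J+2g'(v)|\nabla v|^2-2D_xH\cdot\nabla v .
\]
At maximum points $x_j$ of $|\nabla v|^2-\langle x\rangle/j$ we have $|\nabla v(x_j)|\to S$ and $J(x_j)\le C(1+S^{\beta+1})+o(1)$. Writing the increments of $v$ as integrals of $\nabla v$ and rescaling $y$ gives
\[
|\scrL v(x)|\le \frac1\alpha\int|y|\,|\nabla v(x+y)-\nabla v(x)|\,\nu(\mathrm dy)\le CJ(x)^{1/2}+CS.
\]
The equation at $x_j$ now yields $S^\beta\le C(1+S^{(\beta+1)/2})$, so $S\le C$.

The operator $(1-\scrL)^{-1}$ gains $\alpha>1$ derivatives in H\"older-Zygmund spaces, so the gradient term is of lower order. Differentiating the equation then bounds all higher derivatives. Existence follows by the method of continuity, deforming $H$ to $\langle p\rangle^\beta$. Smoothness in $(q,T)$ follows from the implicit function theorem. For a unit vector $e$, the derivatives $v_1=(e\cdot\nabla_q)v_q^T$ and $v_2=(e\cdot\nabla_q)^2v_q^T$ solve
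\begin{equation}\label{lin}
(T^{-1}-\cA_b)v_1=e\cdot b,\qquad (T^{-1}-\cA_b)v_2=D_p^2H\,(e+\nabla v_1)\cdot(e+\nabla v_1)\ge0 .
\end{equation}
Also $(T^{-1}-\cA_b)\partial_Tv_q^T=T^{-2}v_q^T$. The remaining claims follow from the maximum principle and the same linear estimates.
\end{proof}

\begin{lem}\label{lem:comp}
Let $q$ and $\mu$ be bounded, $T\ge1$ and $a\ge1$. Let $\phi$ be regular with $|\nabla\phi|\le C$, and put $f=\scrL\phi+H(q+\nabla\phi,x)-\mu$. Suppose that $|\phi|+T|f|$ is at most $a$ in $B_{T^6}$ and at most $CT$ in $\R^n$. Let $u$ solve \eqref{HJB} with $\eps=1$ and $u_0=q\cdot x$. Then, for $T\le T'\le2T$, $t\le 2T$ and $|x|\le2T$,
\[
|v_q^{T'}(x)-T'\mu|+|u(t,x)-q\cdot x-t\mu|\le Ca .
\]
\end{lem}

\begin{proof}
With $\Psi=CT^{-4}\langle x\rangle$ we have $|\phi|+T|f|\le a+\Psi$ everywhere. Adding to $\phi$ a multiple of $\Psi$ with coefficient in $[-5,5]$ changes $f$ by at most $C'T^{-4}$. Put $a'=a+2C'$. The functions
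\[
T'\mu+\phi\pm4(a'+\Psi)\qquad\text{and}\qquad q\cdot x+t\mu+\phi\pm(1+2t/T)(a'+\Psi)
\]
are therefore smooth super- and subsolutions of the two problems. They lie above and below the solutions at spatial infinity and, in the second case, at $t=0$. The claim follows by comparison.
\end{proof}

\subsection{Concentration}
Let $v$ solve \eqref{pen}, with drift $b$, and put $k=g'(v)-1/T\ge0$. Define
\[
G_z=\EE_0\int_0^\infty e^{-t/T-\int_0^tk(X_s)\dd s}\,\one_{B(z)}(X_t)\dd t,\qquad \Gamma=\Big(\sum_{z\in\Z^n}G_z^2\Big)^{1/2}.
\]

\begin{lem}\label{lem:conc}
For $m\ge2$ we have $\|v(0)-\bE v(0)\|_{L^m(\bP)}\le Cm\|\Gamma\|_{L^m(\bP)}$.
\end{lem}

\begin{proof}
We use the following consequence of \cite[Theorems 2 and 4]{BBLM}. Let $Z$ be a function of independent variables $\omega_z$. Suppose that resampling $\omega_z$ lowers $Z$ by at most $g_z(\omega)\ge0$. Then
\[
\|Z-\bE Z\|_m\le Cm\,\Big\|\Big(\sum_z g_z^2\Big)^{1/2}\Big\|_m.
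\]
The case of countably many variables follows by conditioning on finitely many and using Jensen's inequality.

Let $v'$ be the solution after $\omega_z$ is changed. On bounded sets of slopes the two Hamiltonians differ by at most $C\one_{B(z)}$. By \eqref{convex} and the concavity of $g$,
\[
(T^{-1}+k-\cA_b)(v-v')\le C\one_{B(z)}.
\]
Hence $v(0)-v'(0)\le CG_z$.
\end{proof}

\section{A first error estimate}\label{sec:base}

Put $\chi_q^T=v_q^T-T\oH(q)$. Then $|\chi_q^T|\le CT$ and
\[
\scrL\chi_q^T+H(q+\nabla\chi_q^T,x)=\oH(q)+\chi_q^T/T .
\]

\begin{prop}\label{prop:base}
Let $1<\alpha<2$, $0<\eta<1/2$ and $M\ge1$, and let $\cK\subset\cB$ be compact. Then
\begin{equation}\label{baseH}
|\oH_T(q)-\oH(q)|\le CT^{-1/2+\eta}\qquad\text{for }q\in\cK,\ T\ge1.
\end{equation}
There is a random variable $\cX=\cO(1)$, $\cX\ge1$, such that
\begin{equation}\label{base}
|\chi_q^\tau(x)|\le\tau^{1/2+\eta}\qquad\text{for all }\tau\ge\cX,\ q\in\cK,\ |x|\le\tau^M .
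\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. A global subsolution.} Let $p_*$ minimize $\oH$. By the gradient bound, $\liminf_Tv_{p_*}^T(0)/T$ is invariant under shifts, so it is almost surely constant. By Fatou's lemma it is at most $\min\oH$. Take a limit of $p_*\cdot x+v_{p_*}^T-v_{p_*}^T(0)$ along a suitable subsequence, which may depend on $\omega$. Almost surely this gives a regular function $w$ with $|\nabla w|\le C$ and
\[
\scrL w+H(\nabla w,x)\le\min\oH .
\]

\emph{Step 2. The penalized process is transient.} Fix $\mu$ with $\min\oH<\mu<\min_{\cK}\oH$. For $q\in\cK$, let $\tilde v$ solve \eqref{pen} with the second choice of $g$. We claim that $G_z\le C$ for all $z$ and all large $T$.

Since $g(\tilde v)\ge-C$, we have $\mu T-\tilde v\le C$. As $\psi(s)\le s\psi'(s)$, it follows that $g(\tilde v)\ge\mu-C/T-Ck$. By \eqref{convex}, the Lipschitz function $f=q\cdot x+\tilde v-w$ satisfies
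\[
\cA_bf\ge c-Ck .
\]
Let $F$ be a primitive of $\langle s\rangle^{-\alpha}$; it is bounded. For $A\ge1$ put $s(x)=(f(x)-f(z))/A$ and $\Phi=F(s)$. Then
\[
\cA_b\Phi=A^{-1}F'(s)\cA_bf+\int\big[F(s+j)-F(s)-F'(s)j\big]\,\nu(\mathrm dy),
\]
where $j=s(x+y)-s(x)$ satisfies $|j|\le C|y|/A$. Split the integral at $|y|=cA\langle s\rangle$. The inner part is at most $CA^{-\alpha}\langle s\rangle^{1-2\alpha}$ in absolute value, and the outer part is at most $CA^{-\alpha}\langle s\rangle^{-\alpha}$. Both are bounded by $CA^{-\alpha}F'(s)$. Since $\alpha>1$, a large fixed $A$ gives $\cA_b\Phi\ge c\one_{B(z)}-Ck$. For a large constant $C'$ we then have
\[
(T^{-1}+k-\cA_b)(C'-\Phi)\ge c\one_{B(z)},
\]
which proves the claim.

Since $\sum_zG_z\le CT$, we get $\Gamma^2\le CT$. Lemma \ref{lem:conc} gives $\tilde v(0)-\bE\tilde v(0)=\cO(T^{1/2})$.

\emph{Step 3. Removing the penalty.} Let $3c_*=\min_\cK\oH-\mu$, and suppose that $T$ is large and
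\begin{equation}\label{above}
\oH_T(q)\ge\mu+c_* .
\end{equation}
By comparison $\tilde v\ge v_q^T$, so $\mu_T:=\bE\tilde v(0)/T\ge\mu+c_*$. By Step 2, stationarity and the gradient bound, $\phi=\tilde v-T\mu_T$ satisfies $|\phi|\le T^{1/2+\eta/4}$ in $B_{T^6}$, outside an event of probability $Ce^{-T^c}$. When this bound holds, the penalty vanishes in $B_{T^6}$, and Lemma \ref{lem:comp} applies with $\mu_T$ in place of $\mu$. Since $|v_q^{T'}|\le CT$ always, we obtain $v_q^{T'}(0)-T'\mu_T=\cO(T^{1/2+\eta/4})$ for $T\le T'\le2T$. In particular,
\begin{equation}\label{doubling}
|\oH_{T'}(q)-\oH_T(q)|\le CT^{-1/2+\eta/4},\qquad v_q^T(0)-T\oH_T(q)=\cO(T^{1/2+\eta/4}).
\end{equation}

By the definition of $\oH$, there are arbitrarily large $T$ with $\oH_T(q)\ge\mu+2c_*$. Start from one of them and double repeatedly. The increments in \eqref{doubling} have a small sum, so \eqref{above} persists, and $\oH_T(q)\to\oH(q)$. The functions $\oH_T$ are uniformly Lipschitz on bounded sets, so the convergence is uniform on $\cK$. Thus \eqref{above} holds for all $q\in\cK$ and all large $T$. Summing \eqref{doubling} gives \eqref{baseH} and $\chi_q^T(0)=\cO(T^{1/2+\eta/4})$.

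\emph{Step 4. The minimal scale.} By Lemma \ref{lem:reg}, the supremum of $|\chi_q^\tau(x)|$ over $T\le\tau\le2T$, $q\in\cK$ and $|x|\le(2T)^M$ is within $C$ of a maximum over $T^C$ points with $x\in\Z^n$. It is therefore $\cO(T^{1/2+\eta/2})$. So \eqref{base} fails for some $\tau\in[T,2T]$ with probability at most $Ce^{-T^c}$. Summing over dyadic $T$ gives $\cX$.
\end{proof}

\section{Large-scale regularity}\label{sec:reg}

From now on $1<\alpha<4/3$, and $\eta\in(0,1/80)$ is defined by
\[
\frac1\alpha=\frac34+20\eta .
\]
Fix a ball $\cK=\overline B_{2s_0}(p_0)\subset\cB$ with $s_0\le1/2$, a slope $p\in B_{s_0}(p_0)$, and a subgradient $\xi\in\partial\oH(p)$. As $\oH>\min\oH$ on $\cK$, we have $c\le|\xi|\le C$. Put
\[
\cE(p,s)=\sup_{|h|\le s}\big[\oH(p+h)+\oH(p-h)-2\oH(p)\big].
\]
By convexity, $0\le\oH(p+h)-\oH(p)-\xi\cdot h\le\cE(p,|h|)$. We call $p$ \emph{$(\Lambda,T)$-flat} if
\[
\cE(p,s)\le\Lambda s^{2-8\eta}\qquad\text{for }T^{-1/4}\le s\le s_0 .
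\]

Fix $\Lambda\ge1$ and $\gamma\in(0,1/10]$, and let $N=10n/\gamma$. By \eqref{tail} we can fix $M$ so large that, for large $\tau$ and all $\theta$ as in \eqref{tail},
\begin{equation}\label{loc}
\EE_x\big[(1+\theta)\varrho_\theta\one_{\{\varrho_\theta>\tau^{\gamma M/2}\}}\big]\le\tau^{-2N}.
\end{equation}
This will let us disregard exits from balls of radius comparable to $\tau^{M}$ or $\tau^{\gamma M}$. Let $\cX$ be given by Proposition \ref{prop:base}. We multiply it by a large constant, so that inequalities valid for large $\tau$ hold for $\tau\ge\cX$. Constants may depend on $\cK,\Lambda,\gamma$, but not on $p$. The rest of this section is deterministic: it uses only \eqref{base}.

In time $\tau$ the process should move a distance $\tau$ along $\xi$ and a distance $\tau^{1/\alpha}$ across it. Accordingly, we split $z=z_\parallel+z_\perp$ with $z_\parallel$ parallel to $\xi$, and set
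\[
|z|_\tau=\Big(\frac{|z_\parallel|^2}{\tau^2}+\frac{|z_\perp|^2}{\tau^{2/\alpha}}\Big)^{1/2},\qquad
[w]_\tau=\sup\big\{|w(x)-w(y)|:\ x,y\in\overline B_{\tau^M},\ |x-y|_\tau\le1\big\}.
\]
For $\tau\ge1$ we have $|z|_\tau\le\tau^{-1/\alpha}|z|$. Subdividing segments gives
\begin{equation}\label{chain}
|w(x)-w(y)|\le[w]_\tau\big(1+|x-y|_\tau\big)\qquad\text{for }x,y\in\overline B_{\tau^M}.
\end{equation}

Given a drift $b$, let $D_t=\int_0^t(b(X_s)-\xi)\dd s$, so that $X_t=x+t\xi+L_t+D_t$. We call $b$ \emph{good at scale $\tau$} if
\[
\PP_x\Big(\sup_{t\le\tau^{1+\eta}}|D_t|>\tau^{3/4+5\eta}\Big)\le\tau^{-N}\qquad\text{for }|x|\le\tau^M/4 .
\]

Finally, a regular function $v$ is an \emph{approximate corrector at scale $T$} if, with
\[
f=\scrL v+H(p+\nabla v,x)-\oH(p),
\]
we have $|\nabla v|+|f|\le C_0$ in $\R^n$ and
\[
|f|\le T^{-1/2+\eta}\ \text{ in }B_{T^M},\qquad \osc_{B_{T^M}}v\le4T^{1/2+\eta}.
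\]
The constant $C_0$ is taken from Lemma \ref{lem:reg}. By \eqref{base}, $\chi_p^{T'}$ is such a function whenever $\cX\le T\le T'\le2T$.

\subsection{Small oscillation gives a good drift}

\begin{lem}\label{lem:drift}
Let $p$ be $(\Lambda,T)$-flat, let $\cX\le\tau\le T$, and let $v$ be an approximate corrector at scale $T$. If $[v]_\tau\le\tau^{1/2+2\eta}$, then the drift $b$ of $v$ is good at scale $\tau$.
\end{lem}

\begin{proof}
Let $\zeta$ be the exit time from $B_{\tau^M/2}$. Put $\hat X_t=X_{t\wedge\zeta}$, $\hat D_t=D_{t\wedge\zeta}$ and
\[
m_t(x)=\EE_x\hat D_t,\qquad \Theta=\sup\big\{|m_t(x)|/\sqrt t:\ x\in\R^n,\ 0<t\le\tau^{1+\eta}\big\}.
\]
Since $|m_t|\le Ct$, the number $\Theta$ is finite.

\emph{Step 1. The means control the fluctuations.} Let $1\le t\le\tau^{1+\eta}$. Write $t=2^Jt_0$ with $1\le t_0<2$, and put
\[
t_j=2^jt_0,\qquad S_j=\sum_{i=0}^{2^{J-j}-1}m_{t_j}(\hat X_{it_j}).
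\]
Then
\[
\hat D_t=(\hat D_t-S_0)+\sum_{j<J}(S_j-S_{j+1})+m_t(x).
\]
The first bracket is a sum of $2^J$ martingale differences bounded by $C$. The Markov property gives $m_{2s}(y)=m_s(y)+\EE_ym_s(\hat X_s)$. Hence $S_j-S_{j+1}$ is a sum of $2^{J-j-1}$ martingale differences bounded by $C\Theta\sqrt{t_j}$. Azuma's inequality, applied to each of these $J+1$ sums, gives for $\lambda\ge C$
\begin{equation}\label{azuma}
\begin{aligned}
\EE_x|\hat D_t|&\le C(1+\Theta)\sqrt t\log\tau,\\
\PP_x\big(|\hat D_t|>\lambda(1+\Theta)\sqrt t\log\tau\big)&\le Ce^{-c\lambda^2}\log\tau .
\end{aligned}
\end{equation}
The first bound is trivial for $t\le1$.

\emph{Step 2. Testing against nearby slopes.} Let $|h|\le s_0$ and $\chi=\chi_{p+h}^\tau$. By \eqref{convex} and \eqref{base},
\[
h\cdot(b-\xi)\le\cA_b(v-\chi)+\cE(p,|h|)+2\tau^{-1/2+\eta}\qquad\text{in }B_{\tau^M}.
\]
Apply Dynkin's formula up to time $t\wedge\zeta$, with $x\in B_{\tau^M/2}$ and $t\le\tau^{1+\eta}$. We bound $\chi$ by \eqref{base} and the increment of $v$ by \eqref{chain}. By \eqref{loc}, the event $\hat X_t\notin B_{\tau^M}$ contributes at most $1$. Thus
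\[
h\cdot m_t(x)\le C\tau^{1/2+2\eta}\big(1+\EE_x|\hat X_t-x|_\tau\big)+t\,\cE(p,|h|).
\]
By \eqref{azuma} and the definition of $\eta$,
\[
\EE_x|\hat X_t-x|_\tau\le C\tau^\eta+\tau^{-1/\alpha}\EE_x|\hat D_t|\le C\tau^\eta+\tau^{-1/4-10\eta}\Theta .
\]
With $\Xi=\tau^{1/2+3\eta}(1+\tau^{-1/4-10\eta}\Theta)$, we conclude that
\[
s\,|m_t(x)|\le C\Xi+t\,\cE(p,s)\qquad\text{for }0<s\le s_0 .
\]

Let $s=\sqrt{\Xi/t}$, which is at least $\tau^{-1/4}$. If $s\le s_0$, flatness gives $\cE(p,s)\le\Lambda\tau^{2\eta}s^2$, so $|m_t(x)|\le C\tau^{2\eta}\sqrt{\Xi t}$. If $s>s_0$, the same bound follows from $|m_t|\le Ct$. Since $m_t=0$ outside $B_{\tau^M/2}$, we obtain
\[
\Theta^2\le C\tau^{4\eta}\Xi\le C\tau^{1/2+7\eta}+C\tau^{1/4}\Theta,\qquad\text{so}\qquad\Theta\le C\tau^{1/4+7\eta/2}.
\]

Now use \eqref{azuma} with $\lambda=\tau^{\eta/2}$ at all integer times $t\le\tau^{1+\eta}$. Since $\hat D$ is Lipschitz in time, $\sup_{t\le\tau^{1+\eta}}|\hat D_t|\le\tau^{3/4+5\eta}$ outside an event of probability $Ce^{-\tau^c}$. For $|x|\le\tau^M/4$, \eqref{loc} gives $\PP_x(\zeta\le\tau^{1+\eta})\le\tau^{-2N}$. So $b$ is good at scale $\tau$.
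\end{proof}

\subsection{A good drift reduces oscillation}
A small displacement $D_t$ does not by itself make the law of $X_t$ smooth. We gain smoothness by stopping just after a long jump.

Fix a smooth even probability density $\phi$ supported in $B_1$, and $c_0>0$ such that $c_0\phi(y)\dd y\le\nu(\mathrm dy)$. Given $\tau$, let $\ell=\tau^{1/\alpha}$ and $\phi_\ell=\ell^{-n}\phi(\cdot/\ell)$. By scaling, $c_0\tau^{-1}\phi_\ell(y)\dd y\le\nu(\mathrm dy)$. We may therefore write $L=L'+L''$ with independent summands, where $L''$ is a compound Poisson process with rate $c_0/\tau$ and jump density $\phi_\ell$.

Let $\theta=\theta_\tau$ be the first jump time of $L''$. It is exponential with mean $\tau/c_0$. If $b$ is good at scale $\tau$, then $|D_t|\le Ct$ gives
\begin{equation}\label{Dtheta}
\EE_x|D_\theta|\le2\tau^{3/4+5\eta}\qquad\text{for }|x|\le\tau^M/4 .
\end{equation}

\begin{lem}\label{lem:osc}
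There is $\kappa\in(0,1/4)$ with the following property for all large $\tau$. Let $b^+$ and $b^-$ be good at scale $\tau$, with expectations $\EE^\pm_x$. Let $w$ be regular, and suppose that
\[
\EE_x^-w(X_\theta)-a\le w(x)\le\EE_x^+w(X_\theta)+a\qquad\text{for }|x|\le\tau^M/4 .
\]
Then
\[
[w]_{\kappa\tau}\le\kappa^{3/4+10\eta}[w]_\tau+2a+\tau^{-N}\|\nabla w\|_\infty .
\]
\end{lem}

\begin{proof}
Let $\Pi$ be the nearest point projection onto $\overline B_{\tau^M}$ for the Hilbert norm $|\cdot|_\tau$. It is $1$-Lipschitz for this norm, so $\tilde w=w\circ\Pi$ satisfies the bound \eqref{chain} on all of $\R^n$. Also
\[
|w-\tilde w|(y)\le2\|\nabla w\|_\infty|y|\,\one_{\{|y|>\tau^M\}}.
\]
Put
\[
W=\phi_\ell*\tilde w,\qquad \overline w(x)=\EE\, W(x+\theta\xi+L'_\theta).
\]
The oscillation of $\tilde w$ on a ball of radius $\ell$ is at most $3[w]_\tau$. Hence both $W$ and $\overline w$ have gradient at most $C[w]_\tau/\ell$ and Hessian at most $C[w]_\tau/\ell^2$.

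In the direction of $\xi$ there is a better bound. If $\scrL'$ is the generator of $L'$, then $\overline w$ solves the resolvent equation
\[
\xi\cdot\nabla\overline w=c_0\tau^{-1}(\overline w-W)-\scrL'\overline w .
\]
The derivative bounds give $|\scrL'\overline w|\le C[w]_\tau\ell^{-\alpha}=C[w]_\tau/\tau$. By Jensen's inequality $\EE|L_t'|\le\EE|L_t|$, so $\EE|\theta\xi+L'_\theta|_\tau\le C$, and \eqref{chain} gives $|\overline w-W|\le C[w]_\tau$. Thus $|\xi\cdot\nabla\overline w|\le C[w]_\tau/\tau$. Since $|\xi|\ge c$, we obtain
\begin{equation}\label{wbar}
|\overline w(x)-\overline w(y)|\le C[w]_\tau|x-y|_\tau .
\end{equation}

The jump at time $\theta$ is independent of the past, so
\[
\EE_x^\pm\tilde w(X_\theta)=\EE_x^\pm W(x+\theta\xi+L'_\theta+D_\theta).
\]
By \eqref{Dtheta}, \eqref{loc} and the bound on $\nabla W$, for $|x|\le\tau^M/4$,
\[
|\EE_x^\pm w(X_\theta)-\overline w(x)|\le C\tau^{-\eta}[w]_\tau+\tfrac12\tau^{-N}\|\nabla w\|_\infty .
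\]
If $|x-y|_{\kappa\tau}\le1$, then $|x-y|_\tau\le\kappa^{1/\alpha}$. Combining this with \eqref{wbar} and the hypothesis on $w$ gives
\[
[w]_{\kappa\tau}\le C(\kappa^{1/\alpha}+\tau^{-\eta})[w]_\tau+2a+\tau^{-N}\|\nabla w\|_\infty .
\]
Since $1/\alpha>3/4+10\eta$, it remains to take $\kappa$ small and then $\tau$ large.
\end{proof}

\subsection{Iteration}

\begin{prop}\label{prop:reg}
Let $p$ be $(\Lambda,T)$-flat, with $T\ge\cX$, and let $v$ be an approximate corrector at scale $T$.
\begin{itemize}
\item[(1)] For every $\tau\in[\cX,T]$ we have $[v]_\tau\le\tau^{1/2+2\eta}$, and the drift of $v$ is good at scale $\tau$.
\item[(2)] If $T^\gamma\ge\cX$ and $v'$ is another approximate corrector at scale $T$, then the oscillation of $v-v'$ in $B_{T^{\gamma/2}}$ is at most $CT^{-1/8}$.
\end{itemize}
\end{prop}

\begin{proof}
(1) By Lemma \ref{lem:drift} it suffices to bound $[v]_\tau$. For $\tau\ge\kappa T$ we have $[v]_\tau\le4T^{1/2+\eta}\le\tau^{1/2+2\eta}$. Suppose that the bound holds at some $\tau\in[\cX,T]$. We prove it at $\kappa\tau$.

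Let $b^+$ be the drift of $v$ and $b^-$ the drift of $\chi=\chi_p^\tau$. Both are good at scale $\tau$ by Lemma \ref{lem:drift}; for $b^-$ we apply that lemma with $T=\tau$. By \eqref{convex},
\[
\cA_{b^-}(v-\chi)\le f-\chi/\tau\le\cA_{b^+}(v-\chi).
\]
In $B_{\tau^M}$ we have $|f-\chi/\tau|\le2\tau^{-1/2+\eta}$ and $|\chi|\le\tau^{1/2+\eta}$. Dynkin's formula and \eqref{loc} show that $w=v$ satisfies the hypothesis of Lemma \ref{lem:osc} with $a=C\tau^{1/2+\eta}$. Therefore
\[
[v]_{\kappa\tau}\le\kappa^{3/4}\tau^{1/2+2\eta}+C\tau^{1/2+\eta}\le(\kappa\tau)^{1/2+2\eta}.
\]

(2) Let $w=v-v'$, and let $b^+$ and $b^-$ be the drifts of $v$ and $v'$. By (1) they are good at every scale $\tau\in[T^\gamma,T]$. By \eqref{convex}, $\cA_{b^-}w\le f-f'\le\cA_{b^+}w$. So Lemma \ref{lem:osc} applies with $a=C\tau T^{-1/2+\eta}$; the terms of order $\tau^{-N}\le T^{-10}$ are smaller than this. We get
\[
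[w]_{\kappa\tau}\le\kappa^{3/4}[w]_\tau+C\tau T^{-1/2+\eta}.
\]
Starting from $[w]_T\le8T^{1/2+\eta}$, this gives $[w]_\tau\le C(\tau/T)^{3/4}T^{1/2+\eta}$ for $\tau=\kappa^jT\ge T^\gamma$. At the last such scale the right side is at most $CT^{-1/8}$, because $\gamma\le1/10$ and $\eta<1/80$. At that scale $B_{T^{\gamma/2}}$ has $|\cdot|_\tau$-diameter at most one.
\end{proof}

\section{Regularity of the effective Hamiltonian}\label{sec:Hbar}

Flatness gives a good drift. We now show that a good drift gives back more flatness than was assumed.

\begin{prop}\label{prop:D2}
If $p\in B_{s_0}(p_0)$ is $(\Lambda,T)$-flat, then $|D^2\oH_T(p)|\le CT^{4\gamma}$.
\end{prop}

\begin{proof}
Let $v_1,v_2$ be as in \eqref{lin}, with $q=p$. We must bound $\bE v_2(0)/T$. Since $0\le v_2\le CT^3$, the event $\{\cX>T^\gamma\}$ contributes at most $C$. So assume $\cX\le T^\gamma$. By Proposition \ref{prop:reg}, the drift $b$ of $v_p^T$ is good at all scales in $[T^\gamma,T]$.

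The function $w=v_1-Te\cdot\xi$ solves $(T^{-1}-\cA_b)w=e\cdot(b-\xi)$. Therefore
\[
w(x)=\frac1T\int_0^\infty e^{-t/T}\,e\cdot\EE_xD_t\dd t .
\]
Goodness at scale $T$ gives $|w|\le CT^{3/4+5\eta}$ in $B_{T^M/4}$. Everywhere, $|w|+|\nabla w|\le CT$.

Let $T^\gamma\le\tau\le\kappa T$ and $|x|\le\tau^M/4$. By Dynkin's formula, \eqref{Dtheta} and \eqref{loc},
\[
|w(x)-\EE_xw(X_\theta)|\le\EE_x|D_\theta|+\frac1T\EE_x\int_0^\theta|w(X_t)|\dd t\le C\tau^{3/4+5\eta}.
\]
Since $\tau^{-N}\|\nabla w\|_\infty\le1$, Lemma \ref{lem:osc} with $b^\pm=b$ gives
\[
[w]_{\kappa\tau}\le\kappa^{3/4+10\eta}[w]_\tau+C\tau^{3/4+5\eta}.
\]
Iterating from $\tau=\kappa T$, we find $[w]_\tau\le C\tau^{3/4+5\eta}$ for $\tau=\kappa^jT\in[T^\gamma,\kappa T]$. The last such scale shows that $w$ oscillates by at most $CT^\gamma$ on each unit ball contained in $B_{T^{\gamma M}}$. Interpolating with $|D^kw|\le C_kT$ for large $k$ gives
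\[
|\nabla v_1|=|\nabla w|\le CT^{2\gamma}\qquad\text{in }B_{T^{\gamma M}/2}.
\]

By \eqref{lin}, $v_2(0)/T\le C\,\EE_0[1+|\nabla v_1(X_{\theta'})|^2]$, where $\theta'$ is an independent exponential time with mean $T$. By \eqref{loc}, this is at most $CT^{4\gamma}+CT^{2-2N}$.
\end{proof}

We define $\cR$ as the set of points of $\cB$ that have a neighbourhood $U$ with the following property: for some $\Lambda$, we have $\cE(p,s)\le\Lambda s^{2-8\eta}$ for all $p\in U$ and $0<s\le1$. This set is open.

\begin{prop}\label{prop:R}
The set $\cB\setminus\cR$ has Hausdorff dimension at most $n-4\eta$, and $\oH\in C^{1,s}_{\rm loc}(\cR)$ for every $s<1$.
\end{prop}

\begin{proof}
\emph{Step 1. Flatness at one point propagates.} Suppose that $p_0\in\cB$ satisfies
\begin{equation}\label{point}
\cE(p_0,s)\le\Lambda_0s^{2-4\eta}\qquad\text{for }0<s\le1,
\end{equation}
with $\Lambda_0\ge1$. We show that $p_0\in\cR$. Take $\Lambda=8\Lambda_0$ and $\gamma=\eta/4$. For a large $T_0$, put
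\[
T_j=2^jT_0,\qquad r_0=T_0^{-(1-\eta)/4},\qquad r_{j+1}=r_j-T_j^{-1/4}.
\]
Then $r_j\ge r_0/2$ for all $j$, because $\sum_jT_j^{-1/4}\le CT_0^{-1/4}$. We claim that every $p\in B_{r_j}(p_0)$ is $(\Lambda,T_j)$-flat.

For $j=0$, subtract from $\oH$ a supporting affine function at $p_0$. For $p\in B_{r_0}(p_0)$ and $T_0^{-1/4}\le s\le s_0$ this gives
\[
\cE(p,s)\le2\Lambda_0(s+r_0)^{2-4\eta}\le\Lambda s^{2-8\eta},
\]
where we used $(1-\eta)(2-4\eta)\ge2-8\eta$.

If the claim holds for $j$, then $|D^2\oH_{T_j}|\le CT_j^\eta$ in $B_{r_j}(p_0)$ by Proposition \ref{prop:D2}. Let $p\in B_{r_{j+1}}(p_0)$ and $T_{j+1}^{-1/4}\le s\le T_j^{-1/4}$. By \eqref{baseH},
\[
\cE(p,s)\le CT_j^\eta s^2+CT_j^{-1/2+\eta}\le CT_j^{-\eta}s^{2-8\eta}.
\]
The constant does not depend on $T_0$ or $j$, so the claim holds for $j+1$ if $T_0$ is large. Hence $p_0\in\cR$.

\emph{Step 2. The exceptional set.} The Laplacian of $\oH$ is a nonnegative Radon measure $\mathfrak m$. By the density theorem \cite[Theorem 6.9]{Mat}, the set of points $p_0$ with
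\[
\limsup_{r\to0}r^{4\eta-n}\mathfrak m(B_r(p_0))=\infty
\]
has zero $(n-4\eta)$-dimensional Hausdorff measure. Let $p_0\in\cB$ lie outside this set. Subtracting a supporting affine function at $p_0$ from $\oH$ leaves a nonnegative subharmonic function that vanishes at $p_0$. Its supremum on $B_s(p_0)$ is at most $C$ times its mean on $\partial B_{2s}(p_0)$. That mean equals
\[
C\int_0^{2s}r^{1-n}\mathfrak m(B_r(p_0))\dd r\le Cs^{2-4\eta}.
\]
So \eqref{point} holds, and $p_0\in\cR$.

\emph{Step 3. Smoothness.} Near a point of $\cR$, Proposition \ref{prop:D2} applies for every $T$ and every $\gamma$. Together with \eqref{baseH} and the choice $T=s^{-5}$, it gives $\cE(p,s)\le Cs^{2-20\gamma}$ for small $s$, locally uniformly in $p$. For $\gamma<1/20$, this bound on second differences means that $\oH$ is locally $C^{1,1-20\gamma}$.
\end{proof}

\section{Delocalization and proofs of the main results}\label{sec:proofs}

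Fix $p\in\cR$. We use Section \ref{sec:reg} with $p_0=p$, and with $\Lambda$ such that $p$ is $(\Lambda,T)$-flat for every $T$. In this section $X$ is the process whose drift is that of $v_p^T$.

\subsection{The optimal process spreads}

\begin{lem}\label{lem:spread}
Let $\cX^{1/\gamma}\le t\le T$, $|x|\le t^{\gamma M}/8$ and $z\in\Z^n$. Then
\[
\PP_x\big(X_t\in B(z)\big)\le Ct^{3n\gamma}\big(\hk_t(x+t\xi-z)+t^{-n}\big).
\]
\end{lem}

\begin{proof}
Let $\tau_0=t^\gamma$ and $\tau_{j+1}=\min(\tau_j^{1+\eta},t)$. Then $\tau_J=t$ for some $J$ bounded in terms of $\gamma$ and $\eta$. By Proposition \ref{prop:reg}, the drift is good at every scale $\tau_j$. Put
\[
Z_j=X_{t-\tau_j}+\tau_j\xi-z,\qquad\text{so that}\qquad Z_J=x+t\xi-z .
\]

We have $Z_j=Z_{j+1}+\Delta L+\Delta D$, with increments taken over $[t-\tau_{j+1},t-\tau_j]$. By \eqref{loc}, $|X_{t-\tau_{j+1}}|\le\tau_j^M/4$ except with probability $t^{-2N}$. Goodness and the Markov property then give $|\Delta D|\le\tau_j^{1/\alpha}$, except with probability $2t^{-10n}$. By \eqref{heat} and the semigroup property,
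\[
\EE_x\hk_{\tau_j}(Z_j)\le C\,\EE_x\hk_{\tau_j}(Z_{j+1}+\Delta L)+Ct^{-n}=C\,\EE_x\hk_{\tau_{j+1}}(Z_{j+1})+Ct^{-n}.
\]
After $J$ steps, $\EE_x\hk_{\tau_0}(Z_0)\le C(\hk_t(x+t\xi-z)+t^{-n})$.

Finally, the drift is bounded, so $X_t\in B(z)$ implies $|Z_0+L_t-L_{t-\tau_0}|\le C\tau_0$. By \eqref{heat}, the conditional probability of this event given $Z_0$ is at most $C\tau_0^{2n+\alpha}\hk_{\tau_0}(Z_0)$. Since $2n+\alpha\le3n$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:fluct}
Let $\varsigma=0$ if $n\ge3$, and let $\varsigma$ be any number in $(\frac{\alpha-1}{2\alpha},\frac12)$ if $n=2$. Then
\[
v_p^T(0)-\bE v_p^T(0)=\cO(T^\varsigma).
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:conc} it suffices to show that $\Gamma=\cO(T^\varsigma)$; here $k=0$. Let $\cX'=2\cX^{1/\gamma}=\cO(1)$. If $T\le\cX'$, then $\Gamma\le\sum_zG_z\le C\cX'$. So assume $T>\cX'$.

For $\cX'\le\tau\le T$ and $|x|\le\tau^{\gamma M/2}$, put
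\[
G_z^\tau(x)=\int_{\tau/2}^\tau\PP_x(X_t\in B(z))\dd t .
\]
Since $|\xi|\ge c$, \eqref{heat} gives $\int_{\tau/2}^\tau\hk_t(y+t\xi)\dd t\le C\tau^{-(n-1)/\alpha}$ for all $y$. By Lemma \ref{lem:spread}, $G_z^\tau(x)\le C\tau^{3n\gamma-(n-1)/\alpha}$. Also $\sum_zG_z^\tau(x)\le C\tau$. Therefore
\[
\|G^\tau(x)\|_{\ell^2}\le C\tau^{\varsigma_0},\qquad \varsigma_0=\frac12\Big(1-\frac{n-1}\alpha+3n\gamma\Big).
\]
Choose $\gamma$ so small that $\varsigma_0<\varsigma$.

Now split the time integral that defines $G_z$, and use the triangle inequality in $\ell^2$. Times up to $\cX'$ contribute at most $C\cX'$. The intervals $[\tau/2,\tau]$ with $\tau=2^{-j}T\ge\cX'$ contribute at most $C\sum_\tau\tau^{\varsigma_0}\le CT^\varsigma$. For the interval $[jT/2,(j+1)T/2]$ with $2\le j\le T$, apply the Markov property at time $(j-1)T/2$. By \eqref{loc} and the bound on $G^T$, its contribution is at most $Ce^{-j/2}(T^{\varsigma_0}+T^{1-2N})$. Each interval with $j>T$ contributes at most $CTe^{-j/2}$. Altogether $\Gamma\le C\cX'+CT^\varsigma$.
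\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The statements about $\cR$ and $\oH$ are Proposition \ref{prop:R}.

(i) Let $T^\gamma\ge\cX$ and $T\le T'\le2T$. By Proposition \ref{prop:reg}(2), the oscillation of $v_p^T-v_p^{T'}$ in $B_{T^{\gamma/2}}$ is at most $CT^{-1/8}$. Summing over dyadic $T$ shows that $v_p^T-v_p^T(0)$ converges locally uniformly to a function $\chi_p$. By Lemma \ref{lem:reg} all derivatives converge locally uniformly as well, and $\chi_p$ is regular with a stationary gradient. The non-local term converges by dominated convergence, because $\alpha>1$. Since $\chi_p^T/T\to0$ locally uniformly by \eqref{base}, the limit solves \eqref{cell}.

Proposition \ref{prop:reg}(1) gives $[\chi_p]_\tau\le\tau^{1/2+2\eta}$ for $\tau\ge\cX$. Taking $\tau=|x|^\alpha$ yields $|\chi_p(x)|\le|x|^{3/4}$ for large $|x|$.

(ii) Let $n\ge3$. The fields $\phi^T=v_p^T-\bE v_p^T(0)$ are stationary, and $\phi^T(0)=\cO(1)$ by Proposition \ref{prop:fluct}. Along a subsequence, $\phi^T(0)$ converges weakly in $L^2(\bP)$ to some $Y=\cO(1)$. For each $x$, the increment $\phi^T(x)-\phi^T(0)$ converges to $\chi_p(x)$ boundedly and almost surely. Hence $\phi^T(x)$ converges weakly to $Y+\chi_p(x)$, and this field is stationary. By the Borel-Cantelli lemma and the gradient bound, it grows more slowly than every positive power of $|x|$.

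Any regular solution of \eqref{cell} with this growth satisfies the gradient bound of Lemma \ref{lem:reg}. It is therefore an approximate corrector at every large scale $T$. Letting $T\to\infty$ in Proposition \ref{prop:reg}(2) shows that two such solutions differ by a constant.

(iii) For $T\ge2$ put
\[
a_T=1+\sup_{B_{T^6}}|v_p^T-T\oH_T(p)| .
\]
By Proposition \ref{prop:fluct}, stationarity and the gradient bound, $a_T=\cO(T^\varsigma\log^CT)$. Apply Lemma \ref{lem:comp} with $\phi=v_p^T-T\oH_T(p)$ and $\mu=\oH_T(p)$. Taking expectations gives $|\oH_{2T}(p)-\oH_T(p)|\le C\,\bE a_T/T$. Summing over dyadic scales,
\[
T\,|\oH_T(p)-\oH(p)|\le CT^\varsigma\log^CT .
\]

Given $\eps$, choose a dyadic $T$ with $T\le1/\eps\le2T$. We have $u_\eps(t,x)=\eps u(t/\eps,x/\eps)$, with $u$ as in Lemma \ref{lem:comp}. That lemma bounds the left side in (iii) by $C\eps(a_T+T^\varsigma\log^CT)$. If $C'$ is large, the sum of $a_T/(T^\varsigma\log^{C'}T)$ over dyadic $T\ge2$ is $\cO(1)$. This proves (iii), since $1-\frac{\alpha-1}{2\alpha}=\frac{\alpha+1}{2\alpha}$. \qed

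\subsection{Proof of Theorem \ref{thm:sharp}}
Let $T=1/\eps$ and $Z=v_p^T(0)$. Linearizing \eqref{cellT} gives
\[
\partial_{\omega_z}Z=\EE_0\int_0^\infty e^{-t/T}\varphi(X_t-z)\dd t\ge0 .
\]
The variables $Y_z=-(\mathsf f'/\mathsf f)(\omega_z)$ are independent and centered, with the same finite variance. Integration by parts gives $\bE[ZY_z]=\bE\,\partial_{\omega_z}Z$. By the inequalities of Bessel and Cauchy-Schwarz, for any finite set $Q\subset\Z^n$,
\[
\operatorname{Var}Z\ge c\sum_{z\in Q}(\bE\,\partial_{\omega_z}Z)^2\ge\frac c{|Q|}\Big(\bE\sum_{z\in Q}\partial_{\omega_z}Z\Big)^2 .
\]
Taking for $Q$ the lattice points of a large fixed ball, and keeping only times $t\le1$, gives $\operatorname{Var}Z\ge c$.

Now let $n=2$, and let $Q$ consist of the lattice points within distance $CT^{1/\alpha}$ of the segment $[0,T\xi]$. Then $|Q|\le CT^{1+1/\alpha}$. For large $T$, the event $\{\cX\le T\}$ has probability at least $1/2$. On this event the drift is good at scale $T$, so $\sup_{t\le T}|X_t-t\xi|\le CT^{1/\alpha}$ with $\PP_0$-probability at least $1/2$. Hence $\bE\sum_{z\in Q}\partial_{\omega_z}Z\ge cT$, and $\operatorname{Var}Z\ge cT^{1-1/\alpha}$. Since $w_\eps(0)=Z/T$, the theorem follows. \qed

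\section{Lipschitz initial data}\label{sec:lip}

We prove Theorem \ref{thm:lip} by a perturbed test function argument, in the spirit of \cite{CDI,ACS}. It uses Proposition \ref{prop:base} with $M=30$, but not Sections \ref{sec:reg}--\ref{sec:proofs}. Let
\[
T=1/\eps,\qquad r=T^{1/\alpha},\qquad \tau=r^{2/3}\ge T^{1/2},
\]
and assume $T\ge C\cX^2$. With $\lambda=C\tau^{-29}$, \eqref{base} gives
\begin{equation}\label{chiglobal}
|\chi_q^\tau(x)|\le\tau^{1/2+\eta}+\lambda\langle x\rangle\qquad\text{for }q\in\cK,\ x\in\R^n .
\end{equation}
Let $u(t,x)=Tu_\eps(t/T,x/T)$ and $U(t,x)=T\overline u(t/T,x/T)$. We must show that $|u-U|\le Cr$ on $[0,T]\times B_T$.

\begin{lem}\label{lem:test}
Let $\phi(t,x)$ be smooth, with $\nabla\phi\in\cK$ and $|D^2_{t,x}\phi|\le C/r$. If $\partial_t\phi\ge\oH(\nabla\phi)$ and $u\le\phi$ at $t=0$, then $u\le\phi+Cr$ on $[0,T]\times B_T$. If both inequalities are reversed, then $u\ge\phi-Cr$ there.
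\end{lem}

\begin{proof}
The two cases are symmetric, and we prove the first. Suppose that
\[
u(t,\cdot)\le\phi(t,\cdot)+A+a\langle x\rangle\qquad\text{with }0\le a\le1.
\]
Fix $x_0$, and let $q=\nabla\phi(t,x_0)$. For $0\le s\le\tau$ put
\[
\Psi(y)=\sqrt{r^2+y^2}-r,\qquad y(s,x)=\sqrt{\tau^2+|x-x_0|^2}+C_2s,
\]
and define
\[
\begin{aligned}
\Phi(s,x)={}&\phi(t,x_0)+q\cdot(x-x_0)+s\oH(q)+\chi_q^\tau(x)+A+a\langle x\rangle\\
&+(1+s/\tau)\big(\tau^{1/2+\eta}+\lambda\langle x\rangle\big)+C_1\Psi(y)+C_3s\,(r^{1-\alpha}+a+\lambda).
\end{aligned}
\]
The Taylor remainder of $\phi(t,\cdot)$ at $x_0$ is at most $C\Psi(|x-x_0|)$. So for large $C_1$, by \eqref{chiglobal}, $\Phi$ lies above $u(t+s,\cdot)$ at $s=0$ and at spatial infinity.

The function $\Psi(y)$ has spatial gradient at most $\Psi'(y)\le1$, and spatial Hessian at most $(2+C_2)/r$. Hence $|\scrL\Psi(y)|\le C(1+C_2)r^{1-\alpha}$. Its contribution to $H(\nabla\Phi,x)$ is at most $CC_1\Psi'(y)$, which is dominated by the time derivative $C_1C_2\Psi'(y)$ if $C_2$ is large. The term $\chi_q^\tau/\tau$ in the equation of $\chi_q^\tau$ is dominated by the time derivative of the term with factor $1+s/\tau$. So $\Phi$ is a supersolution if $C_3$ is large, and $u(t+s,x_0)\le\Phi(s,x_0)$.

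We have $\Psi(y)\le C\tau^2/r$ at $x_0$, and $\phi(t,x_0)+s\oH(q)\le\phi(t+s,x_0)+C\tau^2/r$. Since $x_0$ is arbitrary, the assumed bound holds at time $t+s$, with $a$ replaced by $a+3\lambda$ and with $A$ increased by
\[
C\big(\tau^{1/2+\eta}+\tau^2/r+\tau r^{1-\alpha}+\tau(a+\lambda)\big).
\]
Start from $A=a=0$ and take $\lceil T/\tau\rceil$ steps. Throughout, $a\le CT^{-13}$. The total error on $B_T$ is at most
\[
C+CT\big(r^{-1/3+\eta}+r^{1-\alpha}\big)\le Cr,
\]
because $T=r^\alpha$ and $\alpha+\eta\le4/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Let $\overline L$ be the Legendre transform of $\oH$. The Hopf-Lax formula reads
\[
U(t,x)=\max_{\xi}\big[U(0,x+t\xi)-t\overline L(\xi)\big].
\]
The maximizers are bounded. Since $\cK$ is convex, the formula shows that $\nabla U\in\cK$ almost everywhere.

For the upper bound, mollify $U$ in space and forward in time at scale $r$, and add $Cr$. By Jensen's inequality the result is a smooth supersolution of \eqref{hHJ}, and it lies above $u$ at $t=0$. Lemma \ref{lem:test} gives $u\le U+Cr$.

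For the lower bound, fix $(t_0,x_0)\in[0,T]\times B_T$, a maximizer $\xi$ at this point, and $y_0=x_0+t_0\xi$. Let $g_r$ be the mollification at scale $r$ of $z\mapsto\min_{q\in\cK}q\cdot z$. Put
\[
\phi(t,x)=U(0,y_0)-t\overline L(\xi)+g_r(x+t\xi-y_0)-Cr .
\]
Then $\phi\le u$ at $t=0$, $\nabla\phi\in\cK$, and $\partial_t\phi=\xi\cdot\nabla\phi-\overline L(\xi)\le\oH(\nabla\phi)$. By Lemma \ref{lem:test},
\[
u(t_0,x_0)\ge\phi(t_0,x_0)-Cr\ge U(t_0,x_0)-Cr .
\]
Since $r/T=\eps^{1-1/\alpha}$, the theorem holds with $\cY=C\cX^2$.
\end{proof}

\end{document}
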